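\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\frH}{\mathfrak{H}}
\newcommand{\frP}{\mathfrak{P}}
\newcommand{\frW}{\mathfrak{W}}
\newcommand{\frJ}{\mathfrak{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\zm}{\zeta^{\mathfrak{m}}}
\newcommand{\abs}[1]{{\lvert #1 \rvert}}
\DeclareMathOperator{\reg}{reg}
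\DeclareMathOperator{\Li}{Li}

\title{Relations of multiple zeta values and finite Riemann sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach Riemann sums to Yamamoto's integrals over 2-labeled posets,
and expand them exactly in finite multiple harmonic sums.
We prove that a $\Q$-linear relation of multiple zeta values is motivic
if and only if it is the limit of an identity among these Riemann sums
which holds for every mesh.
Consequently, the integral--series identities associated with trees
span all motivic relations.
We also obtain, for every prime $p$, a divisibility property of
multiple zeta values with large entries.
\end{abstract}

\maketitle

\section{Riemann sums associated with 2-labeled posets}
For an index $\bk=(k_1,\ldots,k_r)$ of positive integers and $N\geq 1$, put
\[\zeta_N(\bk)=\sum_{N>m_1>\cdots>m_r>0}\frac{1}{m_1^{k_1}\cdots m_r^{k_r}}. \]
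If $k_1\geq 2$, this tends to the multiple zeta value (MZV) $\zeta(\bk)$
as $N\to\infty$. We work with integer coefficients, and set
\[\frH=\Z\langle x,y\rangle\supset\frH^1=\Z\oplus\frH y
\supset\frH^0=\Z\oplus x\frH y. \]
An index $\bk$ is identified with the word $z_\bk=z_{k_1}\cdots z_{k_r}$,
where $z_k=x^{k-1}y$. Then $\zeta_N$ is a linear map on $\frH^1$,
multiplicative for the harmonic product $*$.
An element $u\in\frH^1$ is determined by the sequence $(\zeta_N(u))_N$, because
\begin{equation}\label{eq:Li}
\sum_{N\geq 1}\zeta_N(u)t^N=\frac{t}{1-t}\Li_u(t)
\end{equation}
and the multiple polylogarithms $\Li_\bk(t)$ are linearly independent.
Thus no relation of MZVs is satisfied by the truncated series themselves.

The situation changes if one truncates integrals instead of series.
Following Yamamoto \cite{Y1}, let $X$ be a \emph{2-labeled poset},
that is, a finite poset with a map $\delta\colon X\to\{0,1\}$.
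We call $v\in X$ white if $\delta(v)=0$ and black if $\delta(v)=1$.
When all maximal elements are white and all minimal ones are black,
$X$ is called \emph{admissible}, and one has the convergent integral
\[I(X)=\int_{\substack{0<t_v<1\\ t_v<t_{v'}\ (v<v')}}
\prod_{v\text{ white}}\frac{dt_v}{t_v}
\prod_{v\text{ black}}\frac{dt_v}{1-t_v}. \]
Let $\frP^0$ be the free abelian group on the isomorphism classes of
admissible 2-labeled posets, with the product given by disjoint union.
For each linear extension of $X$, read the vertices from the top,
writing $x$ for white and $y$ for black, and let $\rho(X)$ be
the sum of these words. By \cite{Y1}, the map $\rho\colon\frP^0\to\frH^0$
takes products to shuffle products, and $I(X)=\zeta(\rho(X))$.

\begin{dfn}
The \emph{$N$-th Riemann sum} of a 2-labeled poset $X$ is
\[I_N(X)=\sum_{(n_v)}\ \prod_{v\text{ white}}\frac{1}{n_v}
\prod_{v\text{ black}}\frac{1}{N-n_v}. \]
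Here $(n_v)$ runs over the families of integers with $0<n_v<N$ such that
$n_v\leq n_{v'}$ for $v<v'$, the inequality being strict
if $v$ is white and $v'$ is black.
\end{dfn}

Maesaka, Seki and Watanabe \cite{MSW} discovered that $\zeta_N(\bk)$
is exactly equal to a Riemann sum of its iterated integral.
Yamamoto \cite{Y2} extended this to zeta-star values and to certain
Schur multiple zeta values, and Seki \cite{S} derived the extended
double shuffle relations from it. In fact, an exact expansion exists
for every poset.

\begin{thm}\label{thm:finite}
For each 2-labeled poset $X$, there is a unique $S(X)\in\frH^1$ such that
\[I_N(X)=\zeta_N(S(X))\qquad(N\geq 1). \]
It is homogeneous of weight $\abs{X}$.
If $X$ is admissible, then $I_N(X)\to I(X)$ as $N\to\infty$.
\end{thm}

There are many linear identities among the sequences $(I_N(X))_N$,
and each of them gives a relation of MZVs in the limit.
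We denote the group of relations so obtained by
\[R=\bigl\{\rho(\xi)\bigm|\xi\in\frP^0,\ I_N(\xi)=0
\text{ for all }N\geq 1\bigr\}\subset\frH^0. \]
For totally ordered $X$, the sums $I_N(X)$ are the
$\zeta^\diamondsuit$-values of Hirose, Maesaka, Seki and Watanabe \cite{HMSW},
who determined all identities among them.
These cut the $2^{k-2}$ MZVs of weight $k$ down to a Fibonacci number
of generators. This is exponentially larger than the dimension $d_k$
predicted by Zagier, where $\sum_k d_kt^k=(1-t^2-t^3)^{-1}$.
Our main result says that, once general posets are allowed,
nothing is missing. We write $\zm$ for the motivic MZVs \cite{B},
and call $z_\bk$ a \emph{Hoffman word} if all $k_i$ are $2$ or $3$.

\begin{thm}\label{thm:main}
For $u\in\frH^0$, the following conditions are equivalent.
\begin{enumerate}
\item $\zm(u)=0$.
\item There are an odd integer $c$ and an element $\xi\in\frP^0$ such that
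$\rho(\xi)=cu$ and $I_N(\xi)=0$ for all $N\geq 1$.
\end{enumerate}
One can take $\xi$ to be a combination of posets whose Hasse diagrams are trees.
Moreover, $(\frH^0/R)\otimes\Z_{(2)}$ is a free $\Z_{(2)}$-module
with the Hoffman words as a basis.
\end{thm}

Thus the algebra of motivic MZVs is $(\frH^0/R)\otimes\Q$,
which is defined by finite sums of rational numbers alone.

Kaneko and Yamamoto \cite{KY} found a series expression of $I(X)$
when $X$ is obtained by joining a chain and a zigzag. They conjectured
that the resulting integral--series identities, which are linear,
span all relations of MZVs. We obtain the corresponding statement for
arbitrary trees, at the motivic level.
Let $\reg\colon\frH^1\to\frH^0$ be the shuffle regularization with
$\reg(y)=0$ \cite{IKZ}.

\begin{crl}\label{cor:IS}
Every admissible 2-labeled poset $X$ satisfies
\begin{equation}\label{eq:IS}
\zm(\rho(X))=\zm(\reg S(X)),\quad\text{and hence}\quad I(X)=\zeta(\reg S(X)).
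\end{equation}
The identities \eqref{eq:IS} for trees span all $\Q$-linear relations
of motivic MZVs. They span all relations of real MZVs of weight $k$
if and only if Zagier's dimension conjecture holds in weight $k$.
\end{crl}

The key to Theorem \ref{thm:main} is the case $p=2$ of the following congruence.

\begin{thm}\label{thm:congruence}
Let $p$ be a prime, and put $\Sigma_p=\{p+i(p-1)+jp\mid i,j\geq 0\}$.
Suppose that all entries of $\bk$ belong to $\Sigma_p$,
and at least one belongs to $p+\Sigma_p$. Then
\[z_\bk\in R+p\frH^0. \]
In particular, $\zeta(\bk)/p$ is a $\Z$-linear combination of MZVs
of the same weight.
\end{thm}

For $p=2$, the hypothesis means that no entry is $1$ and some entry is
at least $4$. For any $p$, it holds for a nonempty index whose entries are
all at least $p^2-p+2$.

\begin{rem}
Brown \cite[Theorem 1.1]{B} proved that the Hoffman words give a basis of
the motivic MZVs; we use their linear independence.
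Hirose \cite{H} recently proved that they span the MZVs over $\Z_{(2)}$,
and that the confluence relations, which come from iterated integrals
with a moving singularity, give all motivic relations.
The completeness of the associator relations also follows from the proof
of the Deligne--Drinfeld conjecture by OpenAI \cite{O},
simplified by Willwacher \cite{W}.
The idea of reducing modulo $2$ comes from these works, and the case $p=2$
of Theorem \ref{thm:congruence} has a Lie algebra counterpart in \cite{W}.
What Theorem \ref{thm:main} adds is that all the relations hold
\emph{before} passing to the limit. In positive characteristic, identities of
finite sums underlie Ngo Dac's work \cite{ND} on the Zagier--Hoffman conjectures.
A characteristic zero version of that method based on \cite{MSW} was suggested
by Mishiba, and partially achieved in \cite{HMSW}.
\end{rem}

\begin{exa}
Write $[u]$ for the chain with $\rho([u])=u$.
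The substitution $n_v\mapsto N-n_v$ shows that $I_N(X)$ is unchanged when
the order and the colors are both reversed.
For instance $I_N([xxy])=I_N([xyy])$, which lifts $\zeta(3)=\zeta(2,1)$.
If $\bk$ has no entry $1$, then $S([z_\bk])=z_\bk$ by \cite{MSW}. Hence
\[I_N([xy]\amalg[xy])=2I_N([xyxy])+I_N([xxxy]), \]
which lifts $4\zeta(3,1)=\zeta(4)$. This relation cannot be lifted using
chains only. For the poset $X$ with one white vertex above two incomparable
black ones, $\rho(X)=2z_2z_1$ and $S(X)=z_2z_1+z_3$,
so \eqref{eq:IS} is the identity $2\zeta(2,1)=\zeta^\star(2,1)$ of \cite{Y1}.
\end{exa}

\section{Expansion in finite multiple harmonic sums}
The sums $I_N(X)$ break up according to which summation variables coincide.
The pieces are indexed by the following words.

\begin{dfn}
\begin{enumerate}
\item Let $\frW=\Z\langle a_k,b_k\mid k\geq 1\rangle$, where $a_k$ and $b_k$
have weight $k$. We call $a_k$ white and $b_k$ black, and put
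$\delta(a_k)=0$, $\delta(b_k)=1$.
\item A word is \emph{admissible} if it is empty, or begins with a white letter
and ends with a black one. It is \emph{heavy} if it contains a letter of weight
at least $2$. Let $\frW^0$ be the span of the admissible words,
and $\frJ\subset\frW^0$ the span of the heavy admissible words.
\item For a word $w=c_1\cdots c_r$, put
\[\sigma_N(w)=\sum_{(n_i)}\ \prod_{c_i=a_k}\frac{1}{n_i^k}
\prod_{c_i=b_k}\frac{1}{(N-n_i)^k}. \]
The sum is over $N>n_1\geq\cdots\geq n_r>0$, where $n_i=n_{i+1}$ is allowed
only if $c_i$ is white and $c_{i+1}$ is black.
\item Let $\varpi\colon\frW\to\frH$ be the ring homomorphism sending
$a_1$ to $x$, $b_1$ to $y$, and the other letters to $0$.
\end{enumerate}
\end{dfn}

Given $X$, consider the surjections $\lambda\colon X\to\{1,\ldots,r\}$,
for all $r$, which are weakly order-preserving and whose fibers each have
a single color. Record each fiber by the letter of that color
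whose weight is the size of the fiber, starting from the top fiber.
Let $\Gamma(X)\in\frW$ be the sum of the resulting words.
The conditions on $(n_v)$ in $I_N(X)$ say precisely that
$v\mapsto n_v-\delta(v)/2$ is weakly order-preserving.
Sorting the terms by the level sets of this function, we get the first of
the identities
\begin{equation}\label{eq:Gamma}
I_N(X)=\sigma_N(\Gamma(X)),\qquad \rho(X)=\varpi(\Gamma(X));
\end{equation}
the second is clear.

\begin{prp}\label{prp:trees}
We have $\Gamma(\frP^0)=\frW^0$. Every nonempty admissible word is
a $\Z$-linear combination of $\Gamma(X)$ for admissible trees $X$.
\end{prp}
\begin{proof}
The top fiber of $\lambda$ contains a maximal element and the bottom fiber
a minimal one, so $\Gamma(\frP^0)\subset\frW^0$.

For the converse, allow the vertices to carry positive integer weights,
and define $\Gamma$ using the total weight of each fiber.
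An admissible word $w$ can be viewed as a weighted chain, whose image under
$\Gamma$ is $w$ plus shorter admissible words.
So it suffices to reduce an admissible weighted tree $X$ to unweighted ones.
Suppose that a white vertex $v'$ has weight at least $2$.
It is not minimal, so it covers some $v$. Lower its weight by $1$, and add
a white vertex $v''$ of weight $1$ in one of three ways:
on the edge between $v$ and $v'$, as a leaf above $v'$, or as a leaf above $v$.
This gives admissible weighted trees $X_1,X_2,X_3$.
When $\lambda(v)\leq\lambda(v')$, the conditions
$\lambda(v)\leq\lambda(v'')\leq\lambda(v')$ and $\lambda(v')\leq\lambda(v'')$
have the union $\lambda(v)\leq\lambda(v'')$ and the intersection
$\lambda(v'')=\lambda(v')$. Therefore
\[\Gamma(X)=\Gamma(X_1)+\Gamma(X_2)-\Gamma(X_3). \]
Black vertices are treated symmetrically. We conclude by induction on
the total weight minus the number of vertices.
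\end{proof}

To expand $\sigma_N(w)$, we exchange the two factors of a product,
a device familiar from discrete integrable systems \cite{MV}.
Let $\Bbbk$ be $\Z$ or $\F_p$. Regard $n$ and $m$ as indeterminates, and put
\[N=n+m,\qquad\alpha=1/n,\qquad\beta=1/m,\qquad\nu=1/N. \]
By $\alpha\beta=\nu(\alpha+\beta)$ and the uniqueness of partial fractions,
the ring $\Lambda=\Bbbk[\alpha,\beta,\nu]$ decomposes as
\[\Lambda=\Bbbk[\nu]\oplus\Lambda_\alpha\oplus\Lambda_\beta,\qquad
\Lambda_\alpha=\alpha\Bbbk[\alpha,\nu],\quad\Lambda_\beta=\beta\Bbbk[\beta,\nu], \]
and $\Lambda_\alpha\oplus\Lambda_\beta$ is an ideal.
Let $\cR=\bigoplus_k\cR_k$ be a free associative $\Bbbk$-algebra on generators
of positive weight. An \emph{$\alpha$-series} is a formal sum
$1+\sum_{k\geq 1}g_k$, where $g_k\in\cR_k\otimes\Lambda_\alpha$ is homogeneous
of degree $k$ in $\alpha,\nu$. We define $\beta$-series likewise.

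\begin{lem}\label{lem:factor}
For an $\alpha$-series $G$ and a $\beta$-series $H$, there are a unique
$\alpha$-series $\tilde G$ and a unique $\beta$-series $\tilde H$ such that
$HG=\tilde G\tilde H$.
\end{lem}
\begin{proof}
In weight $k$, the equation is
$\tilde g_k+\tilde h_k=(HG)_k-\sum_{0<i<k}\tilde g_i\tilde h_{k-i}$.
The right-hand side lies in $\cR_k\otimes(\Lambda_\alpha\oplus\Lambda_\beta)$,
so it determines $\tilde g_k$ and $\tilde h_k$ recursively.
\end{proof}

We apply this to $\cR=\frW$ and
\[G(\alpha)=1+\sum_{k\geq 1}a_k\alpha^k,\qquad
H(\beta)=1+\sum_{k\geq 1}b_k\beta^k. \]
Define a ring homomorphism $T\colon\frW\to\frW[[\nu]]$ by
$\tilde G=1+\sum T(a_k)\alpha^k$ and $\tilde H=1+\sum T(b_k)\beta^k$.
Modulo $\nu^2$, the product $\alpha^i\beta^j$ ($i,j\geq 1$) is the sum of
$\nu\alpha^i$, present if $j=1$, and $\nu\beta^j$, present if $i=1$.
Hence $HG\equiv GH+\nu[b_1,G]+\nu[H,a_1]$, which gives
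\begin{equation}\label{eq:T1}
T(a_k)\equiv a_k+\nu[b_1,a_k],\qquad
T(b_k)\equiv b_k+\nu[b_k,a_1]\pmod{\nu^2}.
\end{equation}
We now define linear operators $K_k$ on $\frW$, raising the weight by $k$, by
\[K(P):=G(\nu)\,T(P)\,H(\nu)=P+\sum_{k\geq 1}K_k(P)\nu^k. \]
Below, $\langle\ ,\ \rangle$ is the pairing for which words are orthonormal,
and a superscript $\top$ denotes the transpose of a linear map.

\begin{prp}\label{prp:D}
Define a weight-preserving linear map $D\colon\frW\to\frH^1$ by
\begin{equation}\label{eq:D}
D(w)=\sum_{\bk}\bigl\langle w,K_{k_1}\cdots K_{k_r}(1)\bigr\rangle\,z_\bk.
\end{equation}
Then $\sigma_N(w)=\zeta_N(D(w))$ for all $N\geq 1$.
\end{prp}
\begin{proof}
The generating series $P_N=\sum_w\sigma_N(w)w$ is
\[P_N=\prod_{n=N-1}^{1}G\Bigl(\frac1n\Bigr)H\Bigl(\frac1{N-n}\Bigr), \]
with $n$ decreasing from left to right. In the product for $P_{N+1}$,
set aside the first and the last factors and pair off the others:
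\[P_{N+1}=G\Bigl(\frac1N\Bigr)
\Biggl(\prod_{n=N-1}^{1}H\Bigl(\frac1{N-n}\Bigr)G\Bigl(\frac1n\Bigr)\Biggr)
H\Bigl(\frac1N\Bigr). \]
By Lemma \ref{lem:factor}, the middle product is $T(P_N)$ evaluated at $\nu=1/N$.
Thus $P_{N+1}=(1+\sum_kN^{-k}K_k)P_N$. Since $P_1=1$, we obtain
$P_N=\sum_\bk\zeta_N(\bk)K_{k_1}\cdots K_{k_r}(1)$.
\end{proof}

This proves the first two assertions of Theorem \ref{thm:finite},
with $S=D\circ\Gamma$. By \eqref{eq:Gamma} and Proposition \ref{prp:trees},
we also have
\begin{equation}\label{eq:R}
R=\varpi(\frW^0\cap\ker D).
\end{equation}
In particular, $R$ is graded, and trees suffice in its definition.

The element $D(w)$ need not lie in $\frH^0$, even if $w$ is admissible.
By \eqref{eq:D}, it does so when $K_1^\top w=0$.
The next lemma will allow us to arrange this.

\begin{lem}\label{lem:K1}
We have $K_1^\top(\frJ)=\frJ$.
\end{lem}
\begin{proof}
By \eqref{eq:T1}, the operator $K_1$ acts on a word as the sum, over all gaps,
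of the insertion of $(\delta(c)-\delta(c'))(a_1+b_1)$,
where $c$ and $c'$ are the letters to the left and right of the gap.
The two ends count as gaps, if we imagine a black letter before the word
and a white letter after it. Hence
\[K_1^\top(c_1\cdots c_r)=\sum_{i\colon c_i\in\{a_1,b_1\}}
\bigl(\delta(c_{i-1})-\delta(c_{i+1})\bigr)\,
c_1\cdots c_{i-1}c_{i+1}\cdots c_r, \]
with $\delta(c_0)=1$ and $\delta(c_{r+1})=0$.
The first letter is deleted only if the second is white, and the last letter
only if its predecessor is black. So $K_1^\top(\frJ)\subset\frJ$.

Write a heavy admissible word as $w=w'c^ihw''$.
Here $h$ is the first letter of weight at least $2$, $c$ is the letter of
weight $1$ with the same color as $h$, and $i\geq 0$ is maximal. Then
\[K_1^\top(w'c^{i+1}hw'')=\pm w+(\text{words beginning with }w'c^{i+1}h), \]
since the deletions within each run of equal letters in $w'$ cancel.
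In a fixed weight, descending induction on $i$ shows that $w\in K_1^\top(\frJ)$.
\end{proof}

\section{Specializations of the expansion}
We compute $D$ on the elements $\varphi^\top(W)$, for some graded ring
homomorphisms $\varphi\colon\frW\otimes\Bbbk\to\cR$.
By uniqueness, the factorization of Lemma \ref{lem:factor} is compatible with
$\varphi$ and with reduction modulo $p$.

\subsection{Additive polynomials}
We treat the following two cases together:
\begin{enumerate}
\item[(i)] $d=1$, $\cR=\Z\langle A,C\rangle$ and $f(s)=s$;
\item[(ii)] $d=p$, $\cR=\F_p\langle A,B,C\rangle$ and $f(s)=s^p-Bs$.
\end{enumerate}
Here $A$ and $C$ have weight $d$, and $B$ has weight $p-1$.
In both cases $f(n)+f(m)=f(N)$. Define $\varphi$ by
\begin{equation}\label{eq:phi}
\varphi(G)=n^d\bigl(f(n)-A\bigr)^{-1},\qquad
\varphi(H)=m^{-d}\bigl(f(m)+C\bigr).
\end{equation}

\begin{prp}\label{prp:additive}
Let $W=W_1C\,W_2C\cdots W_rC$, where the words $W_i$ do not contain $C$,
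and let $k_i$ be the weight of $W_iC$. Then
\[D(\varphi^\top W)=z_{k_1}\cdots z_{k_r}\quad\text{in }\frH^1\otimes\Bbbk. \]
In case \textup{(ii)}, we also have $K_1^\top\varphi^\top W=0$.
\end{prp}
\begin{proof}
Put $g=f(n)-A$ and $h=f(m)+C$. Their sum $q=f(N)-A+C$ depends only on $N$, and
\[hg^{-1}=qg^{-1}-1=q(g^{-1}h)q^{-1}. \]
Thus $\varphi(H)\varphi(G)=(q\varphi(G)q^{-1})(q\varphi(H)q^{-1})$
is the factorization of Lemma \ref{lem:factor}, and
$\varphi(T(P))=q\varphi(P)q^{-1}$ for all $P$. It follows that
\begin{equation}\label{eq:inner}
\varphi(K(P))=\Bigl(1+\bigl(f(N)-A\bigr)^{-1}C\Bigr)\,\varphi(P)\,
\bigl(1+q^{-1}A\bigr).
\end{equation}
Write $(f(N)-A)^{-1}C=\sum_k\gamma_k\nu^k$. Then $\gamma_k$ is the sum of all
words of weight $k$ which end with $C$ and contain no other $C$.
By \eqref{eq:inner},
\[\varphi\bigl(K_{k_1}\cdots K_{k_r}(1)\bigr)\equiv
\gamma_{k_1}\cdots\gamma_{k_r}\pmod{\cR A}\]
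for every index. Taking the coefficient of $W$ proves the first assertion.
In case (ii), the right-hand side of \eqref{eq:inner} is
$\varphi(P)+O(\nu^p)$, so $\varphi\circ K_1=0$.
\end{proof}

In case (i), take $A=x$ and $C=y$, and write $u^\flat=\varphi^\top u$.
Since $\varphi(a_k)=x^k$, $\varphi(b_1)=y$ and $\varphi(b_k)=0$ for $k\geq 2$,
we get
\begin{equation}\label{eq:MSW}
u^\flat\in\frW^0,\qquad\varpi(u^\flat)=u,\qquad D(u^\flat)=u
\qquad(u\in\frH^0).
\end{equation}
The last identity is the formula of \cite{MSW}.

\begin{proof}[End of the proof of Theorem \ref{thm:finite}]
As in \cite{MSW,S}, we have $\sigma_N(w)\to 0$ for a heavy admissible word
$w=c_1\cdots c_r$. Indeed, if $c_i=a_k$ with $k\geq 2$, then
\[\frac{1}{n_i^k(N-n_r)}\leq\frac{1}{n_i}\cdot\frac{1}{n_r(N-n_r)}
=\frac1N\cdot\frac{1}{n_i}\Bigl(\frac1{n_r}+\frac1{N-n_r}\Bigr), \]
so $\sigma_N(w)=O(N^{-1}\log^rN)$. The case $c_i=b_k$ is symmetric.
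For admissible $X$, we have $\Gamma(X)-\rho(X)^\flat\in\frJ$,
and hence $I_N(X)-\zeta_N(\rho(X))\to 0$.
\end{proof}

\begin{crl}\label{cor:R}
\begin{enumerate}
\item If $w\in\frW^0$ and $D(w)\in\frH^0$, then $\varpi(w)-D(w)\in R$.
\item $R=D(\frJ)\cap\frH^0$.
\item $R*\frH^0\subset R$.
\end{enumerate}
\end{crl}
\begin{proof}
For (1), apply \eqref{eq:R} to $w-D(w)^\flat$. This also gives the inclusion
$\supset$ in (2). Conversely, if $u=\varpi(w)$ with $w\in\frW^0\cap\ker D$,
then $u^\flat-w\in\frJ$ and $D(u^\flat-w)=u$.

For (3), let $u\in R$ and $u'\in\frH^0$. By (2), \eqref{eq:MSW} and
Proposition \ref{prp:trees}, there are $\xi,\xi'\in\frP^0$ with
$\rho(\xi)=0$, $S(\xi)=u$ and $S(\xi')=u'$.
Then $\rho(\xi\xi')=0$, while $I_N(\xi\xi')=I_N(\xi)I_N(\xi')$ gives
$S(\xi\xi')=u*u'$. Now apply (1) to $\Gamma(\xi\xi')$.
\end{proof}

\subsection{Congruences}
We use case (ii) of Proposition \ref{prp:additive}.

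\begin{proof}[Proof of Theorem \ref{thm:congruence}]
First suppose that $k_1\in p+\Sigma_p$. We can choose words $W_i$ in $A$ and $B$
of weight $k_i-p$, with $W_1$ beginning with $A$. Put $W=W_1C\cdots W_rC$.
By \eqref{eq:phi}, the letter $A$ occurs only in the images of white letters,
and $C$ only in the image of $b_p$. So every word occurring in $\varphi^\top W$
begins with a white letter and ends with $b_p$.
Hence $\varphi^\top W$ is the reduction of some homogeneous $w\in\frJ$.

By Proposition \ref{prp:additive}, $K_1^\top w$ is divisible by $p$.
By Lemma \ref{lem:K1}, we may subtract an element of $p\frJ$ from $w$ and assume
that $K_1^\top w=0$. Then $D(w)\in\frH^0$, so $D(w)\in R$ by
Corollary \ref{cor:R}. Since $D(w)\equiv z_\bk\pmod p$,
we have $z_\bk\in R+p\frH^0$.

In general, we use induction on the least $j$ with $k_j\in p+\Sigma_p$.
If $j>1$, the case just proved and Corollary \ref{cor:R} (3) give
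\[(z_{k_1}\cdots z_{k_{j-1}})*(z_{k_j}\cdots z_{k_r})\in R+p\frH^0. \]
One term of this product is the concatenation $z_\bk$.
In every other term, an entry $k_j$ or $k_i+k_j$ occurs before the $j$-th place.
Since $\Sigma_p+\Sigma_p\subset p+\Sigma_p\subset\Sigma_p$,
the induction hypothesis applies to these terms.
Finally, $\zeta(R)=0$ by Theorem \ref{thm:finite}, which gives the last assertion.
\end{proof}

\subsection{Indices without 1}
The following is the main theorem of \cite{HMSW}.
We include a short proof by the present method.

\begin{prp}[\cite{HMSW}]\label{prp:drop1}
For a word $u\in x\frH y$, no index occurring in $S([u])$ has an entry $1$.
\end{prp}
\begin{proof}
Let $\varphi(a_k)=x^k$ and $\varphi(b_k)=y^k$, so that
$\varphi^\top u=\Gamma([u])$.
Let $\varepsilon\in\nu\frH[[\nu]]$ be the solution of
\[\varepsilon=\nu\bigl([y,x]+y\varepsilon+\varepsilon x+\varepsilon^2\bigr), \]
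and put $\tilde x=x+\varepsilon$, $\tilde y=y+\varepsilon$.
This equation is equivalent to
\begin{equation}\label{eq:swap}
(n-x)(m-y)=(m-\tilde y)(n-\tilde x).
\end{equation}
Inverting both sides gives the factorization of Lemma \ref{lem:factor}.
Hence $\varphi\circ K=K'\circ\varphi$, where
\[K'(P)=(1-x\nu)^{-1}P(\tilde x,\tilde y)(1-y\nu)^{-1}
=P+\sum_{k\geq 1}K'_k(P)\nu^k\qquad(P\in\frH). \]
Setting $(n,m)=(N,0)$ and $(0,N)$ in \eqref{eq:swap}, we find
\[(1-x\nu)^{-1}\tilde y=y(1-\tilde x\nu)^{-1},\qquad
\tilde x(1-y\nu)^{-1}=(1-\tilde y\nu)^{-1}x. \]
So every $K'_k$ preserves $y\frH+\frH x$. Moreover
\[K'_1(P)=xP+[y-x,P]+Py=yP+Px\]
lies in this subgroup for all $P$. Thus $K'_{k_1}\cdots K'_{k_r}(1)$
is orthogonal to $u$ whenever some $k_i$ is $1$.
\end{proof}

\begin{crl}\label{cor:span}
The Hoffman words generate $(\frH^0/R)\otimes\Z_{(2)}$.
\end{crl}
\begin{proof}
By Proposition \ref{prp:drop1} and Corollary \ref{cor:R} (1),
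the group $\frH^0/R$ is generated by the indices without $1$.
Those which are not Hoffman words are divisible by $2$ in $\frH^0/R$,
by Theorem \ref{thm:congruence}.
So, in each weight, the quotient of $\frH^0/R$ by the Hoffman words is
a finitely generated abelian group $Q$ with $Q=2Q$.
Such a group is finite of odd order.
\end{proof}

\section{Passage to motivic values}
It remains to show that the relations in $R$ are motivic.
We prove a little more.

\begin{prp}\label{prp:motivic}
For $w\in\frJ$, we have $\zm(\reg D(w))=0$.
\end{prp}

As in Furusho's proof of the double shuffle relations for associators \cite{F},
we evaluate the pentagon equation on linear forms which come from
polylogarithms in two variables.

\subsection{Generating functions}
Let $w$ be a word ending with a black letter. For $n,m\geq 1$, let $f_w(n,m)$ be
the part of the sum $\sigma_{n+m}(w)$ where $n_1=n$.
Define $L_w\in\Q[[U,V]]$ by
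\[\sum_{n,m\geq 1}f_w(n,m)U^nV^m=
\begin{cases}
\dfrac{V}{1-V}\,L_w & \text{if $w$ begins with a white letter},\\[3mm]
\dfrac{U}{1-U}\,L_w & \text{if $w$ begins with a black letter}.
\end{cases}\]
Then $L_w(0,V)=0$ in the first case, and $L_w(U,0)=0$ in the second.
Let $\delta_w$ be the value of $\delta$ on the first letter of $w$.
For the empty word, put $L_w=1$ and $\delta_w=0$.
By \eqref{eq:Li} and Proposition \ref{prp:D},
\begin{equation}\label{eq:diag}
\bar L_w:=L_w(U,U)=\Li_{D(w)}(U).
\end{equation}

The sum of $U^{n'}V^{m'}$ over $n'+m'=n+m$ with $n'>n$ and $m'\geq 1$ is
\[\frac{U\cdot U^nV^m-V\cdot U^{n+m}}{V-U}. \]
If $n'=n$ is also allowed, the first factor $U$ in the numerator is replaced
by $V$. Using the latter formula when a white letter is put before a black one,
and the former otherwise, we obtain
\begin{equation}\label{eq:ODE}
\begin{aligned}
\partial_UL_{a_1w}&=\frac{\bar L_w-L_w}{U-V}+\frac{\delta_wL_w-\bar L_w}{U-1},&
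\partial_UL_{a_{k+1}w}&=\frac{L_{a_kw}}{U},\\
\partial_VL_{b_1w}&=-\frac{\delta_wL_w}{V}+\frac{L_w-\bar L_w}{V-U}
+\frac{(\delta_w-1)L_w}{V-1},&
\partial_VL_{b_{k+1}w}&=\frac{L_{b_kw}}{V}.
\end{aligned}
\end{equation}
The second line also holds for the empty word $w$, since $L_{b_k}=\Li_k(V)$.

\subsection{Linear forms on the braid algebra}
Let $\cA$ be the graded $\Q$-algebra with generators
$e_{12},e_{13},e_{23},e_{24},e_{34}$ and the following relations:
$[e_{12},e_{34}]=[e_{13},e_{24}]=0$, and each of the sums
$e_{12}+e_{13}+e_{23}$ and $e_{23}+e_{24}+e_{34}$ commutes with its three summands.
These say that the system
\begin{equation}\label{eq:KZ}
\partial_U\Psi=\Bigl(\frac{e_{12}}{U}+\frac{e_{23}}{U-V}+\frac{e_{24}}{U-1}\Bigr)\Psi,
\quad
\partial_V\Psi=\Bigl(\frac{e_{13}}{V}+\frac{e_{23}}{V-U}+\frac{e_{34}}{V-1}\Bigr)\Psi
\end{equation}
is integrable. Put $e_0=e_{12}+e_{13}$ and $e_1=e_{24}+e_{34}$.
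The subalgebras
\[\cA_a=\Q\langle e_{13}+e_{23},e_{34}\rangle,\qquad
\cA_b=\Q\langle e_{12}+e_{23},e_{24}\rangle,\qquad
\cA_\Delta=\Q\langle e_0,e_1\rangle\]
commute with $e_{12}$, $e_{13}$ and $e_{23}$, respectively.

The algebra $\cA$ is the enveloping algebra of the braid Lie algebra of
five points on the sphere. As is well known (see e.g.\ \cite{I}),
the elements $e_{12},e_{23},e_{24}$ freely generate an ideal of this Lie algebra,
and the quotient is free on the images of $e_{13},e_{34}$.
By the Poincar\'e--Birkhoff--Witt theorem, $\cA$ has no zero divisors and
\begin{equation}\label{eq:PBW}
\cA=\cA'\oplus e_{12}\cA\oplus e_{23}\cA\oplus e_{24}\cA
\qquad\text{for }\cA'=\cA_a\text{ or }\cA_\Delta.
\end{equation}

Let $\cM=\cA/(\cA e_{12}+\cA e_{13}+\cA e_{23})$, and let $\one\in\cM$ be
the class of $1$. A hat denotes completion with respect to the degree.
The endomorphism $\pi$ of $\cA$ given by
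\[\pi(e_{12})=e_0,\qquad\pi(e_{24})=e_1,\qquad
\pi(e_{13})=\pi(e_{23})=\pi(e_{34})=0\]
is the identity on $\cA_\Delta$, and induces an endomorphism of $\cM$.

\begin{lem}\label{lem:Psi}
The system \eqref{eq:KZ} has a solution $\Psi\in\widehat{\cM}[[U,V]]$
with constant term $\one$. The coefficients of $\Psi(0,V)$ lie in
$\widehat{\cA}_a\one$, those of $\Psi(U,0)$ lie in $\widehat{\cA}_b\one$, and
\begin{equation}\label{eq:Psidiag}
\pi\Psi=\Psi(U,U)=\sum_\bk\Li_\bk(U)\,z_\bk(e_0,-e_1)\one.
\end{equation}
\end{lem}
\begin{proof}
Put $e=e_{12}+e_{13}+e_{23}$. Since $e\one=0$ and $j-e$ is invertible on
$\widehat{\cM}$ for $j\geq 1$, the equation
\begin{equation}\label{eq:Euler}
(U\partial_U+V\partial_V)\Psi
=\Bigl(e+\frac{Ue_{24}}{U-1}+\frac{Ve_{34}}{V-1}\Bigr)\Psi
\end{equation}
determines the homogeneous parts of $\Psi$ recursively from the constant term
$\one$. Multiply the difference of the two sides of the first equation in
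\eqref{eq:KZ} by $U$. By integrability, the result again satisfies
\eqref{eq:Euler}. It is a series of homogeneous rational functions of
positive degree, because $e_{12}\one=e_{23}\one=0$. Hence it vanishes.
The second equation follows in the same way.

The subspace $\cA_a\one$ is stable under $e$ and $e_{34}$, so the recursion gives
the assertion on $\Psi(0,V)$. That on $\Psi(U,0)$ is symmetric.
Finally, $e$ acts as $e_0$ on $\cA_\Delta\one$. So the three members of
\eqref{eq:Psidiag} all solve \eqref{eq:Euler} with the operator on the right
replaced by $e_0+Ue_1/(U-1)$, and have the same constant term.
\end{proof}

By a \emph{form} we mean a linear form on $\cM$ which vanishes in large degrees.
For a form $\ell$ and $e\in\cA$, define the forms $\ell e$ and $\bar\ell$ by
$(\ell e)(\mu)=\ell(e\mu)$ and $\bar\ell=\ell\circ\pi$.
Note that $\ell-\bar\ell$ vanishes on $\cA_\Delta\one$.

\begin{lem}\label{lem:integrate}
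Let $\ell_1,\ell_2,\ell_3$ be forms such that $\ell_1(\cA_a\one)=0$ and
$\ell_2(\cA_\Delta\one)=0$. Then there is a form $\ell$ such that
$\ell(\cA_a\one)=0$ and
\[(\ell e_{12},\ell e_{23},\ell e_{24})=(\ell_1,\ell_2,\ell_3). \]
The same holds with $\cA_b,e_{13},e_{34}$ in place of $\cA_a,e_{12},e_{24}$.
\end{lem}
\begin{proof}
By \eqref{eq:PBW}, the conditions define $\ell$ on $\cA$.
We must check that $\ell(ge)=0$ for $g\in\cA$ and
$e\in\{e_{13}+e_{23},e_{12},e_{23}\}$.
This is automatic for $g\in e_{12}\cA+e_{23}\cA+e_{24}\cA$.
For $g\in\cA_a$, we have $g(e_{13}+e_{23})\in\cA_a$ and
$\ell(ge_{12})=\ell_1(g\one)=0$.
For $g\in\cA_\Delta$, we have $\ell(ge_{23})=\ell_2(g\one)=0$.
By \eqref{eq:PBW}, this covers all cases.
The last statement follows by exchanging the subscripts $2$ and $3$.
\end{proof}

We define forms $\ell_w$ by induction on the weight, imitating \eqref{eq:ODE}.
For the empty word, $\ell_w$ is the coefficient of $\one$.
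We require $\ell_{a_kw}$ to vanish on $\cA_a\one$,
$\ell_{b_kw}$ to vanish on $\cA_b\one$, and
\begin{equation}\label{eq:forms}
\begin{aligned}
\ell_{a_1w}\cdot(e_{12},e_{23},e_{24})
&=(0,\ \bar\ell_w-\ell_w,\ \delta_w\ell_w-\bar\ell_w),\\
\ell_{a_{k+1}w}\cdot(e_{12},e_{23},e_{24})&=(\ell_{a_kw},\ 0,\ 0),\\
\ell_{b_1w}\cdot(e_{13},e_{23},e_{34})
&=(-\delta_w\ell_w,\ \ell_w-\bar\ell_w,\ (\delta_w-1)\ell_w),\\
\ell_{b_{k+1}w}\cdot(e_{13},e_{23},e_{34})&=(\ell_{b_kw},\ 0,\ 0).
\end{aligned}
\end{equation}
As before, all nonempty words here end with a black letter.
Lemma \ref{lem:integrate} applies at each step.
By induction and Lemma \ref{lem:Psi}, the series $\ell_w(\Psi)$ satisfy
\eqref{eq:ODE} with the same initial conditions as $L_w$. Hence
\begin{equation}\label{eq:ellPsi}
\ell_w(\Psi)=L_w.
\end{equation}

\subsection{The pentagon equation}
Let $\cH$ be the algebra of motivic MZVs. Extend $\zm$ to a shuffle homomorphism
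$\frH\to\cH$ with $\zm(x)=\zm(y)=0$; on $\frH^1$ it equals $\zm\circ\reg$.
The motivic Drinfeld associator is the series
$\Phi(A,B)=\sum_u\zm(u)\,u(A,-B)$, summed over all words $u$ in $x,y$.
It satisfies the pentagon equation (\cite{D}, \cite[\S 25.9]{A})
\[\Phi(e_{12},e_{23}+e_{24})\,\Phi(e_{13}+e_{23},e_{34})
=\Phi(e_{23},e_{34})\,\Phi(e_0,e_1)\,\Phi(e_{12},e_{23}). \]
From now on we extend scalars to $\cH$ before completing. Put
\[\mu=\Phi(e_{12},e_{23}+e_{24})\,\Phi(e_{13}+e_{23},e_{34})\one,\qquad
\mu'=\Phi(e_0,e_1)\one. \]
The pentagon equation gives $\mu=\Phi(e_{23},e_{34})\mu'$.
Let $\cE$ be the completed subalgebra generated by $e_{23},e_{24},e_{34}$.
Then
\[Z:=\cE\mu=\cE\mu'. \]
Since $\pi(\cE)\subset\cE$ and $\pi\mu'=\mu'$, we have $\pi(Z)\subset Z$.

\begin{proof}[Proof of Proposition \ref{prp:motivic}]
Compare the coefficients of $\Li_\bk(U)$ in \eqref{eq:diag},
using \eqref{eq:Psidiag} and \eqref{eq:ellPsi}. This gives
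$D(w)=\sum_\bk\ell_w\bigl(z_\bk(e_0,-e_1)\one\bigr)z_\bk$.
Since $e_0\one=0$, it follows that
\begin{equation}\label{eq:value}
\ell_w(\mu')=\zm(\reg D(w)).
\end{equation}

Next we show that
\begin{equation}\label{eq:edge}
\ell_w(e_{34}^j\mu)=0\qquad(j\geq 0)
\end{equation}
for every nonempty admissible word $w$. The form $\ell_w$ vanishes on
$\cA_a\one$. By \eqref{eq:forms}, each of $\ell_we_{12}$ and
$\ell_w(e_{23}+e_{24})$ is either zero or $\pm\ell_{w'}$, for a nonempty
admissible word $w'$ of smaller weight. By induction, $\ell_w$ vanishes on
$\Q\langle e_{12},e_{23}+e_{24}\rangle\cA_a\one$.
This proves \eqref{eq:edge}, because $e_{34}$ belongs to $\cA_a$
and commutes with $e_{12}$ and $e_{23}+e_{24}$.

Finally, we claim that every heavy word $w$ ending with a black letter satisfies
\begin{equation}\label{eq:claim}
\ell_w=\bar\ell_w\quad\text{and}\quad(1-\delta_w)\ell_w=0\qquad\text{on }Z.
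\end{equation}
We use induction on the weight. Write $w=cw'$ with a letter $c$.
The second and third forms in the line of \eqref{eq:forms} defining $\ell_w$
vanish on $Z$. Indeed, they are zero if $c$ has weight at least $2$;
otherwise $w'$ is heavy, and \eqref{eq:claim} applies to $w'$.
Note also that $e_{23}\cE+e_{24}\cE$ and $e_{23}\cE+e_{34}\cE$ are
two-sided ideals of $\cE$, since $e_{23}+e_{24}+e_{34}$ is central in $\cE$.

If $c$ is white, then $\ell_w$ vanishes on $(e_{23}\cE+e_{24}\cE)\mu$.
As $\cE=\cH[[e_{34}]]+e_{23}\cE+e_{24}\cE$, it vanishes on all of $Z$
by \eqref{eq:edge}. So does $\bar\ell_w$, because $\pi(Z)\subset Z$.
If $c$ is black, then $\ell_w$ vanishes on $(e_{23}\cE+e_{34}\cE)\mu'$.
For $g\in\cE$ we have $g-\pi(g)\in e_{23}\cE+e_{34}\cE$,
as one checks on the generators. Hence
\[(\ell_w-\bar\ell_w)(g\mu')=\ell_w\bigl((g-\pi(g))\mu'\bigr)=0. \]
This proves \eqref{eq:claim}.

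For a heavy admissible word we have $\delta_w=0$, so $\ell_w(\mu')=0$.
The proposition follows from \eqref{eq:value}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:IS}]
By Corollary \ref{cor:R} (2) and Proposition \ref{prp:motivic}, we have $\zm(R)=0$.
So $\zm$ induces a map $(\frH^0/R)\otimes\Z_{(2)}\to\cH$.
The Hoffman words generate its source by Corollary \ref{cor:span},
and their images are linearly independent over $\Q$ by Brown's theorem.
Therefore they form a basis, and the map is injective.
This proves the equivalence of (1) and (2).
The statement on trees was noted after \eqref{eq:R}.

Applying Proposition \ref{prp:motivic} to $\Gamma(X)-\rho(X)^\flat\in\frJ$
gives \eqref{eq:IS}. If $S(\xi)=0$, then $\rho(\xi)=\rho(\xi)-\reg S(\xi)$,
so the span of the relations \eqref{eq:IS} for trees contains $R$.
In weight $k$, the space $R\otimes\Q$ has codimension $d_k$,
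the number of Hoffman words, which gives the last assertion.
\end{proof}

\begin{rem}
The trees used above have an unbounded number of branch points.
We have not proved that the smaller family of \cite{KY},
or the extended double shuffle relations of \cite{IKZ},
already give all motivic relations.
Nor do we know whether the odd integer $c$ in Theorem \ref{thm:main}
can always be taken to be $1$.
\end{rem}

\end{document}
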